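\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{Que}{Question}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bl}{\bar\lambda}

\title{Localization with Monomial Tilts and Applications to the\\ Random Tur\'an Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
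We determine the size of the largest $H$-free subgraph of $G(n,p)$ asymptotically, leading constant included, in a polynomial range of densities above the deletion threshold. The result holds for every strictly $2$-balanced graph $H$ that satisfies Sidorenko's inequality, such as an even cycle, a complete bipartite graph or a hypercube. For even cycles the order of magnitude was found by Kohayakawa, Kreuter and Steger in 1998. The proof treats $H$-free graphs as a tensor model and, like the work of Mikulincer and Piana, localizes such a model with non-Gaussian tilts.
\end{abstract}

\section{Introduction}

Stochastic localization studies a high-dimensional measure by multiplying it with a random density that evolves as a martingale. In Eldan's construction \cite{Eldan} this density is Gaussian, which suits quadratic potentials. Mikulincer and Piana \cite{MP} proposed to handle a potential of higher degree with tilts that are themselves of higher degree. They work with unnormalized measures, and they simplify the interaction tensor one factor at a time until the quadratic theory applies. Their aim is a spectral gap for tensor Ising models.

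We study a tensor model from extremal combinatorics, where the tensor counts the copies of a fixed graph and the quantity to be estimated is the total mass. This gives three results.
\begin{itemize}
\item We bound the partition function of a degree-$k$ hard-core model with an error that is polynomially small under mild codegree conditions.
\item We find the leading constant in the random Tur\'an problem, above the deletion threshold, for a large class of bipartite graphs.
\item For the four-cycle we also find the exact order of magnitude for all $n^{-2/3}\ll p\le n^{-1/3-\varepsilon}$.
\end{itemize}

\paragraph{The random Tur\'an problem.}
Let $\ex(G,H)$ be the largest number of edges in an $H$-free subgraph of $G$. Throughout, $H$ is a fixed graph that contains a cycle and has $v_H$ vertices, $k$ edges and $a$ automorphisms. We assume that $H$ is \emph{strictly $2$-balanced}, that is,
\[
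\frac{e_F-1}{v_F-2}<\frac{k-1}{v_H-2}\qquad\text{for every proper subgraph $F\subset H$ with $v_F\ge3$.}
\]
The \emph{deletion threshold} is $p_0=n^{-(v_H-2)/(k-1)}$, and we write $p=\omega p_0$.

When $\omega\to0$, the graph $G(n,p)$ has far fewer copies of $H$ than edges, so almost all edges can be kept. When $\omega\to\infty$, Conlon and Gowers \cite{CG} and Schacht \cite{Schacht} proved that
\[
\ex(G(n,p),H)=\Big(1-\frac1{\chi(H)-1}+o(1)\Big)p\binom n2 .
\]
This is an asymptotic formula unless $H$ is bipartite. In the bipartite case the benchmark is the theorem of Kohayakawa, Kreuter and Steger \cite{KKS}: with high probability,
\begin{equation}\label{eq:KKS}
\ex(G(n,p),C_{2\ell})=\Theta\Big(n^{1+\frac1{2\ell-1}}(\log\omega)^{\frac1{2\ell-1}}\Big)\qquad\text{for }2\le\omega\le n^{1/(2\ell-1)^2}.
\end{equation}

\paragraph{Two questions.} The upper and lower bounds in \eqref{eq:KKS} differ by a constant factor.
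\begin{Que}
What is the constant in \eqref{eq:KKS}, and what replaces \eqref{eq:KKS} for other bipartite graphs?
\end{Que}
There is a natural guess. For a number of edges $m$, set
\begin{equation}\label{eq:beta}
\rho=\frac{2m}{n^2},\qquad \beta=\beta(m)=\frac2a\Big(\frac{\rho}{p_0}\Big)^{k-1}.
\end{equation}
A random graph with $m$ edges has about $\beta m$ copies of $H$. If their number were Poisson, the graph would be $H$-free with probability about $\ee^{-\beta m}$. The expected number of $H$-free subgraphs of $G(n,p)$ with $m$ edges would then be about $(\ee p/\rho)^m\ee^{-\beta m}$, which changes from large to small near $\beta=\log\omega$. So the guess requires the Poisson estimate far outside the range $\beta\to0$ that Janson's inequality covers.
\begin{Que}
Does the Poisson estimate remain correct when $\beta$ is of order $\log n$?
\end{Que}
For a triangle it does not, because bipartite graphs are too numerous. We exclude such competitors by assuming that $H$ is a \emph{Sidorenko graph}: every symmetric $n\times n$ matrix $W$ with non-negative entries satisfies
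\begin{equation}\label{eq:sid}
n^{-v_H}\sum_{\phi:V(H)\to[n]}\ \prod_{yz\in E(H)}W_{\phi(y)\phi(z)}\ \ge\ \Big(n^{-2}\sum_{i,j}W_{ij}\Big)^k .
\end{equation}
Even cycles, the graphs $K_{s,t}$ with $s,t\ge2$, and hypercubes of dimension at least $2$ are strictly $2$-balanced Sidorenko graphs \cite{Sidorenko,Hatami}.

\paragraph{Tensor hard-core models.}
Let $\HH$ be a $k$-uniform hypergraph on a finite set $V$. Let $\Delta_j$ be the largest number of hyperedges containing a given $j$-set, and consider the degree-$k$ form
\[
T(q)=\sum_{e\in\HH}\prod_{v\in e}q_v .
\]
Let $\cA$ be a nonempty family of independent sets of $\HH$ that is closed under taking subsets. Given weights $\lambda_v>0$, define
\[
\lambda(x)=\prod_{v\in x}\lambda_v,\qquad Z=\sum_{x\in\cA}\lambda(x),\qquad \nu(x)=\frac{\lambda(x)}Z .
\]
In our main example $V=E(K_n)$, the hyperedges are the copies of $H$, and $\cA$ consists of the $H$-free graphs.

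The constraint $T(\one_x)=0$ forbids no pair of elements, so a quadratic analysis of $\nu$ has nothing to work with. This changes if we tilt by a monomial $\prod_{v\in S}\one\{v\in x\}$ of large degree. Such a tilt contracts $k-2$ factors of the tensor against $S$ and leaves a constraint on pairs.

To choose $S$, sample $x\sim\nu$ and give its elements independent uniform times in $[0,1]$. Let $S_t$ be the set of elements with time at most $t$. The conditional law of $x$ given $S_t$ is
\begin{equation}\label{eq:tilt}
\nu_t(x)\propto(1-t)^{|x|}\prod_{v\in S_t}\one\{v\in x\}\;\nu(x).
\end{equation}
For $t<1$, let $q_t$ be the random vector with entries
\begin{equation}\label{eq:qt}
q_{t,v}=\frac{\PP(v\in x\setminus S_t\mid S_t)}{1-t},
\end{equation}
and let $\bar q_v=\PP(v\in x)$.

\paragraph{Contributions.} Our first theorem converts a lower bound for $T$ on the bounded vectors $q_t$ into an upper bound for $Z$. Let $b(t)=k(k-1)t^{k-2}(1-t)$, which is a probability density on $[0,1]$.

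\begin{Thm}\label{thm:loc}
Let $k\ge3$ and let $\HH$ be nonempty. Suppose that $\lambda_v\le\bl$ for all $v$, and that
\[
\eta:=\max_{2\le j\le k-1}\Delta_j\bl^{\,k-j}\le1 .
\]
Then $0\le q_{t,v}\le\lambda_v$ and $\EE[q_{t,v}]=\bar q_v$. Moreover,
\[
\log Z\le\sum_{v\in V}\bar q_v\Big(1+\log\frac{\lambda_v}{\bar q_v}\Big)-\int_0^1\EE[T(q_t)]\,b(t)\,\dd t+C_k\sqrt\eta\,\bl^k|\HH| .
\]
\end{Thm}

The error is a power of $n$ smaller than the main term even when $\bl$ exceeds $p_0$ by a small power of $n$. This allows us to answer the first question in a polynomial range.

\begin{Thm}\label{thm:main}
Let $H$ be a strictly $2$-balanced Sidorenko graph. There is $\delta>0$ such that, if $p=\omega p_0$ with $\omega\to\infty$ and $\omega\le n^\delta$, then with high probability
\[
\ex(G(n,p),H)=\Big(1+O\Big(\frac{\log\log\omega}{\log\omega}\Big)\Big)\,\frac{n^2p_0}{2}\Big(\frac a2\log\omega\Big)^{\frac1{k-1}} .
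\]
\end{Thm}

In particular, in this range the constant in \eqref{eq:KKS} is $\frac12(2\ell)^{1/(2\ell-1)}$. To our knowledge, no asymptotic formula for $\ex(G(n,p),H)$ with $p_0\ll p=o(1)$ was known for any bipartite $H$ containing a cycle. The exponent $\delta$ is small and not explicit, and we do not solve the problem for all $p$.

The second question also has a positive answer. Let $\cF_m$ be the set of $H$-free graphs on $[n]$ with $m$ edges.

\begin{Thm}\label{thm:count}
Let $H$ be a strictly $2$-balanced Sidorenko graph. There are $c,\sigma>0$ such that, uniformly over $m$ with $\rho\ge p_0$ and $\beta\le c\log n$,
\[
|\cF_m|=\binom{\binom n2}{m}\exp\big(-\beta m+O(n^{-\sigma}m)\big).
\]
\end{Thm}

For the four-cycle the same process gives explicit exponents.

\begin{Thm}\label{thm:C4}
Let $p=\omega n^{-2/3}$ with $\omega\to\infty$, and fix $\varepsilon>0$. The following hold with high probability.
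\begin{itemize}
\item If $\omega\le n^{1/12}$, then $\ex(G(n,p),C_4)\le(1+o(1))\,n^{4/3}\big(\frac12\log\omega\big)^{1/3}$.
\item If $\omega\le n^{1/3-\varepsilon}$, then $\ex(G(n,p),C_4)=\Theta_\varepsilon\big(n^{4/3}(\log\omega)^{1/3}\big)$.
\end{itemize}
\end{Thm}

The second item extends \eqref{eq:KKS} for $C_4$ from $\omega\le n^{1/9}$ to $\omega\le n^{1/3-\varepsilon}$. In the added range, the upper bound of Morris and Saxton \cite{MS} is $O(n^{4/3}\log^2n)$. The exponent $1/3$ is best possible, because they also give a lower bound of order $p^{1/2}n^{3/2}$.

\paragraph{Further related works.}
The bipartite problem goes back to F\"uredi \cite{Furedi} and to Haxell, Kohayakawa and \L uczak \cite{HKL}. Later bounds for cycles, complete bipartite graphs, theta graphs and general graphs use hypergraph containers \cite{MS,McS,JL}, and they lose at least a constant factor. Nie and Spiro \cite{NS} showed that if $H$ is not Sidorenko, then $\ex(G(n,p),H)/(n^2p_0)$ grows like a power of $\omega$, up to a factor $n^{o(1)}$. So that hypothesis cannot be dropped from Theorem \ref{thm:main}.

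The Poisson estimate for $\beta\to0$ is due to Pr\"omel and Steger \cite{PS}. The closest recent work concerns the critical regime, which corresponds to constant $\beta$. Jenssen, Perkins, Potukuchi and Simkin \cite{JPPS1} computed non-existence probabilities in part of that regime. Kwan and Pham \cite{KP} and the same four authors \cite{JPPS2} then obtained variational formulas throughout it. We claim no novelty for Theorem \ref{thm:count} when $\beta$ is bounded. Its content is the range $\beta\le c\log n$ with a polynomially small error, and we use both features in the proof of Theorem \ref{thm:main}.

Several ingredients are borrowed. The process \eqref{eq:tilt} is the negative-fields localization of Chen and Eldan \cite{CE}, which is related to the field dynamics of \cite{CFYZ}. Stochastic formulas for a partition function with Poisson noise appear in \cite{KL}. Controlling correlations by the entropy gained under conditioning is the pinning lemma \cite{Montanari,RT}, and Kozma and Samotij \cite{KS} used entropy and random conditioning for lower tails in hypergraphs. Combining a rough second moment with concentration is Frieze's method \cite{Frieze}. Our lower bound on $|\cF_m|$ rests on the work of Bohman and Keevash \cite{BK}. From \cite{MP} we take the general theme of non-Gaussian tilts for tensor models, and none of its theorems is used.

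\paragraph{Overview.} Section \ref{sec:tensor} collects facts about the tensor of copies of $H$. Section \ref{sec:loc} analyzes the localization and proves Theorem \ref{thm:loc}. Theorems \ref{thm:main} and \ref{thm:count} are proved in Section \ref{sec:turan}, and Theorem \ref{thm:C4} in Section \ref{sec:C4}. Section \ref{sec:larger} discusses what remains open. Two elementary lemmas are proved in the appendix.

\paragraph{Conventions.} We identify a set with its indicator vector, and a graph with its edge set. We write $S+v$ for $S\cup\{v\}$, and $|q|=\sum_vq_v$ for a non-negative vector $q$. We set $h(r)=r\log r-r+1\ge0$, with $0\log0=0$. Unless indicated otherwise, constants depend only on $H$ (in Section \ref{sec:loc}, only on $k$), and $n$ is large. We shall use the identity
\begin{equation}\label{eq:legendre}
\max_{y\ge0}\ y\Big(1+\log\frac\lambda y-\gamma\Big)=\lambda\ee^{-\gamma}.
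\end{equation}

\section{The tensor of copies of $H$}\label{sec:tensor}
In this section $V=E(K_n)$ and $\HH$ is the hypergraph of copies of $H$. Note that $n^{v_H-2}p_0^{k-1}=1$.

\subsection{Codegrees}
\begin{Lem}\label{lem:codeg}
There is $\kappa\in(0,1)$ such that $n^{\kappa-1}\le p_0\le n^{-\kappa}$, and $\Delta_jp_0^{k-j}=O(n^{-\kappa})$ for $2\le j\le k-1$.
\end{Lem}
\begin{proof}
Since $H$ contains a cycle and is strictly $2$-balanced, $0<(v_H-2)/(k-1)<1$. This gives the bounds on $p_0$. A set of $j$ edges that spans a copy of $F\subset H$ lies in $O(n^{v_H-v_F})$ copies of $H$. For $2\le j\le k-1$, the quantity $n^{v_H-v_F}p_0^{k-j}=n^{2-v_F}p_0^{1-j}$ is a negative power of $n$, by strict balance.
\end{proof}

\subsection{The $H$-free process}
This process starts from the empty graph. A non-edge is \emph{open} if adding it creates no copy of $H$, and each step adds a uniformly random open pair. The following is the estimate on open pairs contained in \cite[Theorem 1.4]{BK}, written in the notation \eqref{eq:beta}.

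\begin{Thm}[Bohman and Keevash]\label{thm:BK}
For strictly $2$-balanced $H$ there are $c_1,\sigma_1>0$ such that the following holds with high probability. For every $i$ with $\beta(i)\le c_1\log n$, the number of open pairs after $i$ steps is $(1\pm n^{-\sigma_1})\frac{n^2}2\ee^{-k\beta(i)}$.
\end{Thm}

We now fix the constants
\[
\sigma=\tfrac14\min(\kappa,\sigma_1),\qquad c=\min\Big(c_1,\frac{\sigma}{48k^2}\Big),
\]
and call $m$ \emph{admissible} if $\rho\ge p_0$ and $\beta\le c\log n$. For admissible $m$ we put
\[
\Phi=m(1-\log\rho-\beta),\qquad \bl=\rho\,\ee^{2k\beta+1},\qquad L=\bl/p_0 .
\]
Then $1\le L\le n^{3kc}$ and $m\ge n^2p_0/2\ge n^{1+\kappa}/2$. Consequently,
\begin{equation}\label{eq:sizes}
L^{2k}\le n^{\sigma/8},\qquad \eta=O(L^kn^{-\kappa}),\qquad \bl^k|\HH|\le2L^km,\qquad \sqrt\eta\,\bl^k|\HH|=O(n^{-\sigma}m).
\end{equation}
By Stirling's formula, Theorem \ref{thm:count} is the assertion that $\log|\cF_m|=\Phi+O(n^{-\sigma}m)$. One half of it follows at once.

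\begin{Cor}\label{cor:lower}
For admissible $m$, we have $\log|\cF_m|\ge\Phi-O(n^{-\sigma}m)$.
\end{Cor}
\begin{proof}
The first $m$ steps satisfy the estimate of Theorem \ref{thm:BK} with probability at least $1/2$. The probability of any one such run is the reciprocal of the product of the numbers of open pairs. Also $k\sum_{i<m}\beta(i)=k\beta\sum_{i<m}(i/m)^{k-1}\le\beta m$. So there are at least $\frac12(1-n^{-\sigma_1})^m(n^2/2)^m\ee^{-\beta m}$ such runs. Each graph arises from at most $m!\le\ee m(m/\ee)^m$ of them.
\end{proof}

\subsection{Linear bounds on the tensor}
For $A,B\subset[n]$ and a pair $v=\{i,j\}$, let
\[
w_{AB}(v)=\tfrac12\big(\one\{i\in A,\,j\in B\}+\one\{j\in A,\,i\in B\}\big)\in[0,1].
\]
The one-sided discrepancy of $y\in\mathbb R^V$ is
\[
\disc(y)=\max_{A,B\subset[n]}\ \sum_{v\in V}w_{AB}(v)\,(y_v-\rho).
\]
It is non-negative, convex, and non-decreasing in each coordinate. The next lemma is proved in Appendix \ref{app:linear}.

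\begin{Lem}\label{lem:linear}
Let $H$ be Sidorenko, let $m$ be admissible, and let $q\in[0,\bl]^V$. Then
\begin{align}
T(q)&\ge k\beta|q|-(k-1)\beta m-O(n^{-\sigma}m),\label{eq:Tlow}\\
T(q)&\le\beta|q|+2kL^{k-1}\disc(q).\label{eq:Tup}
\end{align}
\end{Lem}

\section{Localization with monomial tilts}\label{sec:loc}
We return to a general hypergraph $\HH$ and family $\cA$. We first express $\log Z$ exactly through pair correlations along the process. We then bound these correlations from below, one tensor factor at a time. The assumption on $\eta$ is needed only in Section \ref{sec:peel}.

\subsection{The unnormalized mass}
For $S\subset V$ and $t\in[0,1]$, the mass of the tilted measure is
\[
Z_t(S)=\sum_{x\in\cA,\ x\supset S}(1-t)^{|x\setminus S|}\lambda(x\setminus S).
\]
We have $Z_0(\emptyset)=Z$. If $S\in\cA$ then $Z_t(S)\ge Z_1(S)=1$, and otherwise $Z_t(S)=0$. The law of $S_t$ is
\begin{equation}\label{eq:law}
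\pi_t(S)=t^{|S|}\lambda(S)\,Z_t(S)/Z .
\end{equation}
For $S\in\cA$, define
\[
q_v(t,S)=\lambda_v\frac{Z_t(S+v)}{Z_t(S)}\quad\text{for }v\notin S,\qquad q_v(t,S)=0\quad\text{for }v\in S .
\]
By \eqref{eq:tilt}, $q_v(t,S_t)$ is the quantity $q_{t,v}$ in \eqref{eq:qt}. For fixed $S$, the function $t\mapsto q_v(t,S)$ is either identically zero, or smooth and positive on $[0,1]$. Inside expectations, $S$ stands for $S_t$ and $q_v$ for $q_v(t,S_t)$. Terms multiplied by a vanishing $q_v$ are read as zero.

\begin{Lem}\label{lem:basic}
We have $q_v\le\lambda_v$. For every function $F$ on $\cA$,
\begin{equation}\label{eq:insert}
\EE\big[\one\{w\in S\}F(S)\big]=t\,\EE\big[q_wF(S+w)\big].
\end{equation}
In particular, $\PP(U\subset S_t)\le\lambda(U)$ for every $U\subset V$. If $F(t,S)$ is smooth in $t$, then
\begin{equation}\label{eq:gen}
\frac{\dd}{\dd t}\EE[F(t,S_t)]=\EE\Big[\partial_tF+\sum_wq_w\big(F(t,S+w)-F(t,S)\big)\Big].
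\end{equation}
\end{Lem}
\begin{proof}
Since $\cA$ is closed under taking subsets, $x\mapsto x\setminus\{v\}$ maps the terms of $Z_t(S+v)$ injectively to equal terms of $Z_t(S)$. Hence $q_v\le\lambda_v$.

For $w\notin S$, \eqref{eq:law} gives $\pi_t(S+w)=t\,q_w(t,S)\,\pi_t(S)$, which is \eqref{eq:insert}. Iterating it bounds $\PP(U\subset S_t)$. Differentiating the definition of $Z_t$ gives
\begin{equation}\label{eq:dZ}
\partial_t\log Z_t(S)=-\sum_wq_w(t,S).
\end{equation}
Therefore
\[
\partial_t\pi_t(S)=\sum_{w\in S}q_w(t,S\setminus\{w\})\,\pi_t(S\setminus\{w\})-\pi_t(S)\sum_wq_w(t,S),
\]
because each term of the first sum equals $\pi_t(S)/t$. This is \eqref{eq:gen}.
\end{proof}

\subsection{A sum rule}
When $q_vq_w>0$, define the pair correlation $r_{vw}=q_v(t,S+w)/q_v(t,S)$. Then $r_{vv}=0$, and for $v\ne w$,
\[
r_{vw}=\frac{Z_t(S+v+w)\,Z_t(S)}{Z_t(S+v)\,Z_t(S+w)}=r_{wv}.
\]
If $q_w(t,S)=0$, then $q_w(t,S')=0$ for every $S'\supset S$ in $\cA$. The \emph{entropy production} at time $t$ is
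\[
I(t)=\EE\sum_{v,w}q_vq_w\,h(r_{vw}).
\]

\begin{Prop}\label{prop:sum}
For every $t$ we have $\EE[q_{t,v}]=\bar q_v$. Moreover,
\[
\log Z=\sum_v\bar q_v\Big(1+\log\frac{\lambda_v}{\bar q_v}\Big)-\int_0^1(1-t)\,I(t)\,\dd t .
\]
\end{Prop}
\begin{proof}
By \eqref{eq:dZ} and the symmetry of $r$,
\[
\partial_tq_v=-\sum_wq_vq_w(r_{vw}-1).
\]
Applying \eqref{eq:gen} to $F=q_v$ shows that $\EE[q_v]$ is constant in $t$. At $t=0$ it equals $\bar q_v$.

Next, let $g(y)=y\log(y/\lambda_v)$. We have $g(yr)-g(y)-g'(y)y(r-1)=y\,h(r)$. Hence, by \eqref{eq:gen}, the function $\Psi(t)=\EE\sum_vq_v\log(q_v/\lambda_v)$ satisfies $\Psi'=I$.

Finally, apply \eqref{eq:gen} to $F=\log Z_t(S)$, which equals $\log Z$ at time $0$ and vanishes at time $1$. This yields
\[
\log Z=\sum_v\bar q_v-\int_0^1\Psi(t)\,\dd t=\sum_v\bar q_v-\Psi(0)-\int_0^1(1-t)\,I(t)\,\dd t.\qedhere
\]
\end{proof}

\subsection{Contracting the tensor one factor at a time}\label{sec:peel}
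Assume the hypotheses of Theorem \ref{thm:loc} and write $D=\bl^k|\HH|$. Since $\Delta_{k-1}\ge1$, we have $\bl\le\eta\le1$. The definition of $\eta$ gives
\begin{equation}\label{eq:pairs}
\sum_{\substack{e\ne e'\in\HH\\ |e\cap e'|\ge2}}\bl^{\,|e\cup e'|}\le D\sum_{s=2}^{k-1}\binom ks\Delta_s\bl^{\,k-s}\le C\eta D .
\end{equation}
Fix $t$. Let $\mathbf u=(u_1,\dots,u_k)$ range over all orderings of all hyperedges, and define
\[
M_j=\EE\sum_{\mathbf u}\one\{u_1,\dots,u_j\in S\}\prod_{i>j}q_{u_i},\qquad 0\le j\le k-2 .
\]
Thus $M_0=k!\,\EE[T(q_t)]$, while $M_{k-2}$ is quadratic in $q$. We first bound the quadratic form by the entropy production.

\begin{Lem}\label{lem:quad}
We have $I(t)\ge M_{k-2}/(k-2)!-C\eta D$.
\end{Lem}
\begin{proof}
For $v\ne w$, let $n_{vw}$ count the hyperedges $e\ni v,w$ with $e\setminus\{v,w\}\subset S$. Then $M_{k-2}=(k-2)!\,\EE\sum_{v\ne w}q_vq_wn_{vw}$. If $n_{vw}\ge1$, then $S+v+w\notin\cA$, so $r_{vw}=0$ and $h(r_{vw})=1$. Hence
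\[
I(t)\ge\EE\sum_{v\ne w}q_vq_w\Big(n_{vw}-\binom{n_{vw}}2\Big).
\]
By Lemma \ref{lem:basic}, two distinct hyperedges $e,e'\ni v,w$ contribute at most $\bl^{\,|e\cup e'|}$ to the subtracted term. Now apply \eqref{eq:pairs}.
\end{proof}

The main step is that replacing one factor $q$ by the revealed set $S$ has a cost that is controlled by the same entropy production.

\begin{Lem}\label{lem:peel}
For $0\le j\le k-3$, we have $M_{j+1}\ge tM_j-C\sqrt{\eta D\,I(t)}$.
\end{Lem}
\begin{proof}
Applying \eqref{eq:insert} with $w=u_{j+1}$ gives
\[
M_{j+1}=t\,\EE\sum_{\mathbf u}\one\{u_1,\dots,u_j\in S\}\prod_{i>j}q_{u_i}\prod_{i>j+1}r_{u_iu_{j+1}} .
\]
Non-negative numbers satisfy $\prod_ir_i\ge1-\sum_i(1-r_i)_+$. By the symmetry between the positions $i>j+1$,
\[
tM_j-M_{j+1}\le k\,\EE\sum_{v,w}q_vq_w(1-r_{vw})_+\,B_{vw},
\]
where
\[
B_{vw}=\bl^{\,k-j-2}\,\#\{\mathbf u:\ u_{j+1}=w,\ u_{j+2}=v,\ u_1,\dots,u_j\in S\}.
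\]
Since $(1-r)_+^2\le2h(r)$, the Cauchy--Schwarz inequality yields
\[
tM_j-M_{j+1}\le k\sqrt{2I(t)}\,\Big(\bl^2\,\EE\sum_{v,w}B_{vw}^2\Big)^{1/2}.
\]
It remains to bound the expression in parentheses by $C\eta D$. Expand it over pairs $\mathbf u,\mathbf u'$ that agree in positions $j+1$ and $j+2$. Let $e,e'$ be the underlying hyperedges, and let $U,U'$ be the sets of their first $j$ entries. By Lemma \ref{lem:basic}, such a pair contributes at most
\[
\bl^{\,2+2(k-j-2)+|U\cup U'|}=\bl^{\,2k-2-|U\cap U'|}.
\]
If $e\ne e'$, then $|U\cap U'|\le|e\cap e'|-2$, so the contribution is at most $\bl^{\,|e\cup e'|}$ and \eqref{eq:pairs} applies. If $e=e'$, then $|U\cap U'|\le j\le k-3$, so the contribution is at most $\bl^{\,k+1}$. These last terms sum to at most $C\bl D\le C\eta D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
The claims about $q_t$ are contained in Lemma \ref{lem:basic} and Proposition \ref{prop:sum}. Let $J(t)=k(k-1)t^{k-2}\EE[T(q_t)]$, so that $J(t)\le k^2D$. Applying Lemma \ref{lem:peel} $k-2$ times and then Lemma \ref{lem:quad}, we obtain
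\[
I(t)\ge J(t)-C\sqrt{\eta D\,I(t)}-C\eta D .
\]
Either $I(t)\ge J(t)$, or $I(t)\le k^2D$. In both cases $I(t)\ge J(t)-C'\sqrt\eta\,D$. Substituting this into Proposition \ref{prop:sum} completes the proof.
\end{proof}

\section{Random Tur\'an numbers}\label{sec:turan}
We use Theorem \ref{thm:loc} twice: first for a single $H$-free graph, and then for a pair of them. Throughout the section, $H$ is a strictly $2$-balanced Sidorenko graph, $V=E(K_n)$, and $m$ is admissible. Note that $\rho|V|\le m$.

\subsection{Counting $H$-free graphs}
\begin{Prop}\label{prop:first}
Uniformly over $f\in[0,1]^V$,
\[
\log\sum_{G\in\cF_m}\exp\Big(\sum_{v\in G}f_v\Big)\le\Phi+\rho\sum_{v\in V}(\ee^{f_v}-1)+O(n^{-\sigma}m).
\]
\end{Prop}
\begin{proof}
Let $\cA$ be the family of all $H$-free graphs, and take $\lambda_v=\rho\,\ee^{k\beta+f_v}\le\bl$. By Theorem \ref{thm:loc}, \eqref{eq:sizes} and \eqref{eq:Tlow},
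\[
\log Z\le\sum_v\bar q_v\Big(1+\log\frac{\lambda_v}{\bar q_v}-k\beta\Big)+(k-1)\beta m+O(n^{-\sigma}m).
\]
By \eqref{eq:legendre}, the sum over $v$ is at most $\rho\sum_v\ee^{f_v}\le m+\rho\sum_v(\ee^{f_v}-1)$. Keeping only the graphs with $m$ edges shows that $Z$ is at least $(\rho\ee^{k\beta})^m$ times the sum in the statement. Rearranging gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Combine the case $f=0$ of Proposition \ref{prop:first} with Corollary \ref{cor:lower}.
\end{proof}

Let $\xi=n^{-\sigma/4}$, and call a graph $G$ \emph{flat} if $\disc(G)\le\xi m$. Subgraphs of flat graphs are flat. Let $\cR$ be the set of flat graphs in $\cF_m$.

\begin{Lem}\label{lem:flat}
We have $\log|\cR|\ge\Phi-O(n^{-\sigma}m)$.
\end{Lem}
\begin{proof}
Fix $A,B\subset[n]$, and apply Proposition \ref{prop:first} with $f=\frac\xi2w_{AB}$. We have $\ee^{f_v}-1\le f_v+\xi^2/4$. So the number of $G\in\cF_m$ with $\sum_{v\in G}w_{AB}(v)>\rho\sum_vw_{AB}(v)+\xi m$ is at most
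\[
\exp\big(\Phi-\tfrac14\xi^2m+O(n^{-\sigma}m)\big).
\]
There are $4^n$ choices of $A$ and $B$. Since $n=O(n^{-\kappa}m)$ and $\xi^2=n^{-\sigma/2}$, Corollary \ref{cor:lower} shows that all but a vanishing fraction of $\cF_m$ is flat.
\end{proof}

\subsection{Pairs of $H$-free graphs}
\begin{Prop}\label{prop:second}
If $\rho\le p\le1$, then
\[
\PP\big(\ex(G(n,p),H)\ge m\big)\ge\exp\Big(-\frac{\rho\,\ee^\beta}{p}\,m-O(n^{-\sigma/8}m)\Big).
\]
\end{Prop}
\begin{proof}
Let $Y$ count the members of $\cR$ contained in $G(n,p)$. Then $\PP(Y>0)\ge(\EE Y)^2/\EE[Y^2]$, and
\begin{equation}\label{eq:ratio}
\frac{\EE[Y^2]}{(\EE Y)^2}=\frac1{|\cR|^2}\sum_{G,G'\in\cR}p^{-|G\cap G'|}.
\end{equation}
We bound this sum by the partition function of a three-coloured model.

Let $V'=V\times\{0,1,2\}$, and write a subset of $V'$ as a triple of graphs $x=(x^0,x^1,x^2)$. Let $\cA'$ consist of the triples of disjoint graphs for which $x^0$ is flat and both $x^0\cup x^1$ and $x^0\cup x^2$ are $H$-free. This family is closed under taking subsets.

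Let $\HH'$ consist of the copies of $H$ whose edges are coloured from $\{0,1\}$ or from $\{0,2\}$. Every member of $\cA'$ is independent in $\HH'$. The size and the codegrees of $\HH'$ are at most $3^k$ times those of $\HH$, so \eqref{eq:sizes} continues to hold up to constants. By inclusion and exclusion, the form of $\HH'$ is
\[
T'(q)=T(q^0+q^1)+T(q^0+q^2)-T(q^0).
\]
Give the colours $1$ and $2$ the weight $z=\rho\ee^{k\beta}$, and the colour $0$ the weight $z^2/p$. Both weights are at most $\bl/2$. Let $Z'$ be the partition function. A pair $G,G'\in\cR$ determines the triple $(G\cap G',\,G\setminus G',\,G'\setminus G)\in\cA'$, which has weight $z^{2m}p^{-|G\cap G'|}$. By \eqref{eq:ratio} and Lemma \ref{lem:flat},
\begin{equation}\label{eq:ratio2}
\log\frac{\EE[Y^2]}{(\EE Y)^2}\le\log Z'-2\log\big(z^m|\cR|\big)\le\log Z'-2m-2(k-1)\beta m+O(n^{-\sigma}m).
\end{equation}

We now run the localization on $\cA'$. Apply \eqref{eq:Tlow} to the first two terms of $T'$ and \eqref{eq:Tup} to the third. This gives
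\[
T'(q_t)\ge k\beta\big(|q_t^1|+|q_t^2|\big)+(2k-1)\beta|q_t^0|-2(k-1)\beta m-2kL^{k-1}\disc(q_t^0)-O(n^{-\sigma}m).
\]
Since $x^0$ is flat, Lemma \ref{lem:thin} in the appendix gives $\EE[\disc(q_t^0)]\le\xi m+2\sqrt{mn}/(1-t)$. Therefore
\[
L^{k-1}\int_0^1\EE[\disc(q_t^0)]\,b(t)\,\dd t\le L^{k-1}\big(\xi m+2k\sqrt{mn}\big)=O(n^{-\sigma/8}m).
\]
We insert these bounds into Theorem \ref{thm:loc}. We then use \eqref{eq:legendre} with $\gamma=k\beta$ for the colours $1$ and $2$, and with $\gamma=(2k-1)\beta$ for the colour $0$. The result is
\[
\log Z'\le|V|\Big(2\rho+\frac{\rho^2\ee^\beta}p\Big)+2(k-1)\beta m+O(n^{-\sigma/8}m).
\]
Together with \eqref{eq:ratio2} and $\rho|V|\le m$, this proves the proposition.
\end{proof}

\subsection{The leading constant}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\delta=c/2$ and write $X=\ex(G(n,p),H)$. Choose integers $m_+$ and $m_-$ with
\[
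\beta(m_+)=\log\omega+2+o(1),\qquad \beta(m_-)=\log\omega-3\log\log\omega+o(1).
\]
Both are admissible. By \eqref{eq:beta}, both agree with the expression in the theorem up to the stated error.

For the upper bound, let $m=m_+$. Since $p/\rho\le\omega$, Proposition \ref{prop:first} gives
\[
\PP(X\ge m)\le|\cF_m|\,p^m\le\exp\big(m(1+\log\omega-\beta+o(1))\big)=\ee^{-(1+o(1))m}.
\]

For the lower bound, let $m=m_-$ and $\epsilon=1/\log\omega$. Here $\rho/p_0=O((\log\omega)^{1/(k-1)})$. Hence $\rho\le p$, and
\[
\frac{\rho\,\ee^\beta}p=O\big((\log\omega)^{\frac1{k-1}-3}\big)=o(\epsilon^2).
\]
Since also $n^{-\sigma/8}=o(\epsilon^2)$, Proposition \ref{prop:second} yields $\PP(X\ge m)\ge\exp(-o(\epsilon^2m))$.

Changing one edge changes $X$ by at most one, and the event $X\ge s$ is certified by $s$ edges. For such variables, Talagrand's inequality \cite[Theorem 7.7.1]{AS} states that
\[
\PP\big(X\le m-u\sqrt m\big)\,\PP(X\ge m)\le\ee^{-u^2/4}\qquad\text{for all }u>0.
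\]
Taking $u=\epsilon\sqrt m$, we get $\PP(X\le(1-\epsilon)m)\le\exp(-(\frac14-o(1))\epsilon^2m)\to0$.
\end{proof}

\section{The four-cycle}\label{sec:C4}
For $C_4$, the quadratic form left by the tilt is a sum of squares up to a diagonal term. We can therefore skip Section \ref{sec:peel} and allow much larger weights. Let $\cA$ be the family of $C_4$-free graphs on $[n]$, with $\lambda_v=\lambda$ for all $v$.

\begin{Prop}\label{prop:C4}
Let $\lambda=\ee^\gamma n^{-2/3}$, where $\gamma\to\infty$ and $\gamma\le\frac13\log n$. Then
\[
\log Z\le\big(\tfrac38+o(1)\big)\gamma^{4/3}n^{4/3}.
\]
\end{Prop}
\begin{proof}
Let $A$ be the adjacency matrix of $S=S_t$, and let $Q$ be the symmetric matrix of $q_t$, with zero diagonal. Note that $Q_{ij}A_{ij}=0$ for all $i,j$. Put $M=QA$ and $P=\sum_{i,j}M_{ij}$.

If two non-edges $v,w$ of $S$ form a four-cycle with two edges of $S$, then $h(r_{vw})=1$. This four-cycle is unique, since otherwise $S$ itself would contain one. So $I(t)$ is at least the expected sum of $q_vq_w$ over all such cycles and ordered pairs $(v,w)$. Adjacent pairs contribute
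\[
\sum_i\sum_{j\ne l}Q_{ij}Q_{il}(A^2)_{jl}=\|M\|_{\rm HS}^2-\sum_{i,j}Q_{ij}^2\deg_S(j)\ge\|M\|_{\rm HS}^2-\lambda P .
\]
Disjoint pairs contribute $\frac12\Tr(M^2)$; the degenerate closed walks vanish because $Q_{ij}A_{ij}=0$. If $M_+$ and $M_-$ are the symmetric and antisymmetric parts of $M$, then
\[
\|M\|_{\rm HS}^2+\tfrac12\Tr(M^2)=\tfrac32\|M_+\|_{\rm HS}^2+\tfrac12\|M_-\|_{\rm HS}^2\ge\frac{3P^2}{2n^2}.
\]

Let $d=2\EE|x|/n$ and $K=\frac1n\EE\sum_i\deg_x(i)(\deg_x(i)-1)$. Then $K\ge0$, and $K\ge d(d-1)$ by convexity. By \eqref{eq:qt}, $\EE[q_v\one\{w\in S\}]=t\,\PP(v,w\in x)$ for $v\ne w$. Hence $\EE P=tnK$, and
\[
I(t)\ge\tfrac32t^2K^2-\lambda ntK .
\]
Proposition \ref{prop:sum} and Jensen's inequality now give
\[
\log Z\le\frac{nd}2\Big(1+\log\frac{\lambda n}d\Big)-\frac{K^2}8+\frac{\lambda nK}6 .
\]

Fix $\theta\in(0,1)$ and write $d=sn^{1/3}$. Since $s(1-\log s)\le1$, the first term is at most $\frac12(s\gamma+1)n^{4/3}$. Since $\lambda n\le n^{2/3}$, the last term is at most $\theta K^2/8+n^{4/3}/(18\theta)$. Also $K^2\ge(1-\theta)d^4-O_\theta(1)$. Thus
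\[
n^{-4/3}\log Z\le\max_{s\ge0}\Big(\frac{s\gamma}2-(1-\theta)^2\frac{s^4}8\Big)+O_\theta(1)=\frac38(1-\theta)^{-2/3}\gamma^{4/3}+O_\theta(1).
\]
As $\theta$ is arbitrary and $\gamma\to\infty$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C4}]
Take $\gamma=\min(4\log\omega,\frac13\log n)$. For every $m$,
\[
\PP\big(\ex(G(n,p),C_4)\ge m\big)\le|\cF_m|\,p^m\le Z\,(p/\lambda)^m=Z\,\ee^{-m(\gamma-\log\omega)} .
\]
By Proposition \ref{prop:C4}, with high probability
\[
\ex(G(n,p),C_4)\le\big(\tfrac38+o(1)\big)\frac{\gamma^{4/3}}{\gamma-\log\omega}\,n^{4/3}.
\]
For $\omega\le n^{1/12}$, this equals $(\frac12+o(1))(4\log\omega)^{1/3}n^{4/3}$, which is the first item. For $n^{1/12}\le\omega\le n^{1/3-\varepsilon}$, it is $O(\varepsilon^{-1}n^{4/3}(\log n)^{1/3})$. The lower bound in the second item follows from Theorem \ref{thm:main} at $\min(\omega,n^\delta)$, because $\ex(G,C_4)$ is monotone in $G$.
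\end{proof}

\section{Larger densities}\label{sec:larger}
We close with the two restrictions that determine $\delta$. Nothing in this section is claimed as a result.

On the side of the upper bound, Theorem \ref{thm:loc} estimates the revealed set and the vector $q_t$ by the same crude bound $\bl$. Section \ref{sec:C4} shows that keeping them separate can gain a power of $n$. It would be interesting to do this for longer even cycles, and to remove the logarithmic gap in \cite{MS} over the whole range where the polynomial order stays constant.

On the side of the lower bound, the only input that produces $H$-free graphs is Theorem \ref{thm:BK}. It is available only while $\beta\le c_1\log n$. In particular, we do not know whether the formula of Theorem \ref{thm:main} holds for $C_4$ all the way to $\omega=n^{1/3-\varepsilon}$. Our proof is also non-constructive: it gives no efficient way to find a nearly extremal subgraph of $G(n,p)$.

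\appendix
\section{Linear bounds on the tensor}\label{app:linear}
\begin{proof}[Proof of Lemma \ref{lem:linear}]
Let $W$ be the symmetric matrix of $q$, with zero diagonal. Let $\Sigma$ be the sum in \eqref{eq:sid} over all maps $\phi$. The injective maps contribute $aT(q)$, and the others contribute at most $v_H^2n^{v_H-1}\bl^k=O(L^km/n)$.

Put $s=|q|/m$, so that $n^{-2}\sum_{i,j}W_{ij}=s\rho$. Since $n^{v_H}\rho^k=a\beta m$, inequality \eqref{eq:sid} gives
\[
T(q)\ge\beta m\,s^k-O(L^km/n).
\]
The tangent bound $s^k\ge ks-(k-1)$ now yields \eqref{eq:Tlow}.

For \eqref{eq:Tup}, let $g,g':[n]\to[0,1]$. A bilinear form on a product of cubes is maximized at a pair of corners, and the diagonal of $W-\rho$ is negative. Therefore
\[
\sum_{i,j}(W_{ij}-\rho)\,g(i)g'(j)\le2\,\disc(q).
\]
In $\Sigma$, replace the factors belonging to $k-1$ of the edges of $H$ by $\rho$, one at a time. When treating the edge $yz$, fix the images of all other vertices. The product of the remaining $k-1$ factors then has the form $\bl^{\,k-1}g(\phi(y))g'(\phi(z))$ with $g,g'$ as above. So each replacement lowers the sum by at most $2n^{v_H-2}\bl^{\,k-1}\disc(q)=2L^{k-1}\disc(q)$. At the end the sum equals $2n^{v_H-2}\rho^{k-1}|q|=a\beta|q|$. Since $aT(q)\le\Sigma$, this proves \eqref{eq:Tup}.
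\end{proof}

\section{Discrepancy along the localization}\label{app:thin}
\begin{Lem}\label{lem:thin}
In the three-coloured model of Proposition \ref{prop:second}, for $t<1$,
\[
\EE[\disc(q_t^0)]\le\xi m+\frac{2\sqrt{mn}}{1-t}.
\]
\end{Lem}
\begin{proof}
Let $y$ be the indicator vector of the unrevealed part of $x^0$. By \eqref{eq:qt}, $q_t^0=\EE[y\mid S_t]/(1-t)$. By convexity, $\EE[\disc(q_t^0)]\le\EE[\disc(y/(1-t))]$. Moreover,
\[
\disc\Big(\frac y{1-t}\Big)\le\disc(x^0)+\frac1{1-t}\max_{A,B}\sum_{v\in x^0}w_{AB}(v)\big(y_v-(1-t)\big).
\]
The graph $x^0$ is flat, so $\disc(x^0)\le\xi m$. Taking $A=B=[n]$ shows that $|x^0|\le2m$.

Given $x$, the variables $y_v$ with $v\in x^0$ are independent Bernoulli variables of mean $1-t$. By Hoeffding's lemma, each of the $4^n$ sums is centred and sub-Gaussian with variance proxy $m/2$. Their maximum therefore has expectation at most $\sqrt{mn\log4}\le2\sqrt{mn}$.
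\end{proof}

\end{document}
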